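# The crosscap number of a knot is NP-complete

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that deciding whether a knot in $S^3$ has crosscap number at most $k$ is NP-complete, and that it is NP-hard even for hyperbolic knots. The same problem for the orientable genus lies in NP ∩ co-NP. Our reduction starts from Min-UnCut and preserves approximation ratios. Combined with the recent inapproximability theorem for Min-UnCut, it shows that no polynomial-time computable quantity gives two-sided linear bounds on the crosscap numbers of all knots, unless P = NP. For alternating knots we give an exact formula that can be evaluated in polynomial time.

## 1. Introduction

We work in the PL category, and all homology has $\mathbb Z/2$ coefficients. A *spanning surface* for a knot $K\subset S^3$ is a compact connected embedded surface with boundary $K$. The *crosscap number* $C(K)$ is the least first Betti number $b_1$ of a non-orientable spanning surface. With this convention the unknot has $C=1$.

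Let $b(K)$ be the least $b_1$ of any spanning surface, orientable or not. Adding a half-twisted band shows that
$$b(K)\le C(K)\le b(K)+1. \tag{1}$$

### Previous results

Kalfagianni and Lee [KL] sought easily computed estimates for $C(K)$. For prime alternating non-torus knots they proved
$$\lceil T_K/3\rceil+1\le C(K)\le T_K+1,$$
where $T_K$ is determined by two coefficients of the Jones polynomial and can be read from an alternating diagram. They asked how far such two-sided bounds extend. McConkey [Mc] extended them to certain Conway sums, and showed that $T_K$ gives neither linear bound in general.

Exact methods for alternating knots are due to Adams and Kindred [AK], Ito and Takimura [IT], and Kindred [Ki]. For arbitrary knots, Burton and Ozlen [BO] computed $C(K)$ up to an error of one. Jaco, Rubinstein, Spreer and Tillmann [JRST] then gave an exact algorithm, which enumerates fundamental normal surfaces.

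Several related problems are known to be NP-hard:

- knot genus, when the ambient 3-manifold is part of the input (Agol, Hass and Thurston [AHT]);
- the Thurston complexity of an unoriented link with many components (Lackenby [La2]);
- embedding a given closed non-orientable surface in a given 3-manifold (Burton, de Mesmay and Wagner [BMW]).

In these problems one must choose among exponentially many homology classes. A knot in $S^3$ offers no such choice, and its genus problem lies in NP ∩ co-NP [AHT, La1]. To my knowledge, no hardness result was known for the crosscap number of knots in $S^3$.

### New results

**Theorem A.** *Given a diagram of a knot $K\subset S^3$ and an integer $k\geq 1$, deciding whether $C(K)\le k$ is NP-complete. The problem remains NP-hard for hyperbolic knots.*

So, unless NP = co-NP, sharp lower bounds on the crosscap number do not always have efficiently checkable certificates. For the orientable genus, sutured hierarchies provide such certificates [La1].

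Let $G=(V,E)$ be a graph and $X\subset V$. Call an edge *uncut* if both or neither of its ends lie in $X$. Let $u(X)$ be the number of uncut edges, and put $u(G)=\min_X u(X)$. Computing $u(G)$ is the *Min-UnCut* problem. The hardness in Theorem A comes from the following statement.

**Theorem B.** *There are an absolute constant $c$ and an algorithm with the following property. Its input is an integer $W\ge1$ and a connected loopless multigraph $G$ with $m$ edges and minimum degree at least $3$. In time polynomial in $m$ and $W$, it outputs a diagram of a hyperbolic knot $K$ with*
$$|C(K)-2W\,u(G)|\le cm .$$

Min-UnCut is NP-hard to approximate within every constant factor. This was known under the Unique Games Conjecture [KKMO], and is proved unconditionally in the recent preprint [OA]. We use this result only in the next corollary.

**Corollary C.** *Suppose that $q$ is a polynomial-time computable rational-valued function of knot diagrams, and that there are constants $a,A,B>0$ with*
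$$a\,q(D)-B\le C(K)\le A\,q(D)+B$$
*for every diagram $D$ of every hyperbolic knot $K$. Then P = NP.*

Thus no efficiently computable replacement for $T_K$ extends the Kalfagianni–Lee theorem to all knots, unless P = NP. This does not decide their question about bounds from the full Khovanov homology, which is itself hard to compute. It does show that any quantity giving such linear bounds is NP-hard to compute.

Section 6 complements these results with a polynomial-time formula for alternating knots.

### Idea of the proof

We build a 2-complex in $S^3$ that has a complementary handlebody for each vertex of $G$ and a wall of genus $W$ for each edge. Each $X\subset V$ gives a spanning surface that uses the walls of the uncut edges.

The main task is to rule out all other spanning surfaces. We thread the knot through each handlebody so that its complement there contains many disjoint submanifolds without essential annuli, each carrying the homology of the handlebody. A minimal surface must miss one of these in every handlebody. The sides on which they lie then determine a set $X$, and a cup product argument forces the surface to pay for every uncut edge.

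Encoding choices by branched surfaces goes back to [AHT] and [BMW]. The relation between cut problems and mod 2 bounding chains in Euclidean space appears in [BMN]. Our submanifolds are built with the tools of Myers [My].

## 2. Excellent manifolds

A compact connected 3-manifold in $S^3$ with non-empty boundary is *excellent* if:

- it is irreducible and is not a ball;
- its boundary is incompressible;
- every incompressible properly embedded annulus or torus in it is boundary parallel.

A knot with excellent exterior is hyperbolic, by Thurston's theorem [Th]. We use two results of Myers.

**(M1)** [My, Theorem 1.1] *Every non-empty system of properly embedded arcs in a ball or a solid torus is homotopic, fixing its endpoints, to one whose exterior is excellent.*

**(M2)** [My, Lemma 2.1] *Cut a compact connected 3-manifold $M\subset S^3$ along a two-sided properly embedded surface $S$, possibly disconnected. Suppose that*

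- *every resulting piece is excellent;*
- *every component of $S$ has negative Euler characteristic;*
- *every boundary curve of either copy of $S$ is essential in the boundary of its piece.*

*Then $M$ is excellent.*

Myers assumes that the copies of $S$, and their complements in the boundaries of the pieces, are incompressible. Our hypotheses imply that these surfaces are $\pi_1$-injective. By van Kampen's theorem it also follows that **each piece is $\pi_1$-injective in $M$**.

We apply (M1) only to a fixed finite list of arc systems. The resulting excellent systems are built into the algorithm.

**Lemma 2.1.** *Let $Y_1,\dots,Y_s$ be disjoint, excellent, $\pi_1$-injective submanifolds of $S^3\setminus K$. Then $K$ has a spanning surface $F$ with $b_1(F)=b(K)$ that meets at most $b(K)$ of the $Y_i$.*

*Proof.* Put $S=\bigcup\partial Y_i$. Among spanning surfaces with $b_1=b(K)$ that are transverse to $S$, choose $F$ so that $F\cap S$ has as few curves as possible. If there are none, then $F$ misses every $Y_i$. So assume there are some.

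No curve of $F\cap S$ bounds a disc in $S$. Otherwise, surger $F$ along an innermost such disc and keep the component containing $K$. This removes a curve without increasing $b_1$.

Every curve of $F\cap S$ is therefore non-trivial in $\pi_1(S^3\setminus K)$. Hence every piece of $F$ cut along these curves has $\chi\le0$.

No component of $F\cap Y_i$ is an annulus. Such an annulus would be incompressible, hence boundary parallel. Pushing the region of parallelism out of $Y_i$ would remove curves from $F\cap S$.

No component is a Möbius band either. The frontier of its regular neighbourhood would be an incompressible annulus, hence boundary parallel. This annulus winds twice around the neighbourhood, so the region of parallelism lies on its other side. Then $Y_i$ would be a solid torus, which is not excellent.

So each $Y_i$ that meets $F$ contains a piece with $\chi\le-1$. The Euler characteristics of all the pieces add up to $1-b(K)$, and the lemma follows. ∎

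The next lemma produces many excellent submanifolds from a small number of arcs.

**Lemma 2.2.** *Let $g\ge2$, $1\le r\le g$ and $N\ge1$. A handlebody $R$ of genus $g$ contains a system of $r$ properly embedded arcs with the following properties.*

1. *Its exterior $P$ is excellent.*
2. *The interior of $P$ contains $N$ disjoint, excellent, $\pi_1$-injective submanifolds $Y$, and $H_1(Y)\to H_1(R)$ is onto for each of them.*
3. *The system is assembled from $gN$ blocks taken from a fixed finite list.*

*Proof.* Let $\Omega$ be the rectangle $[0,g]\times[0,1]$ with a hole in the middle of each unit square. Write $R=\Omega\times[0,N]$. This is a stack of $N$ *slabs* $\Omega\times[i-1,i]$. Each slab is a row of $g$ solid torus *blocks*, and consecutive blocks meet in a disc.

Place arcs in each slab as follows.

- The first block has an arc from its bottom face to its right disc, and another from its right disc to its top face.
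- Each middle block has two arcs from its left disc to its right disc.
- The last block has one arc with both ends on its left disc.

Choose the endpoints to match between blocks and between slabs. The union over all slabs is then a single arc. In $r-1$ blocks of the bottom slab, add a further arc with both ends on the bottom face.

There are at most six kinds of block. Using (M1), replace the arcs in each kind by arcs that join the same endpoints and have excellent exterior.

Within a slab, the block exteriors are glued along twice-punctured discs. The boundary curves of these discs are essential in the boundaries of the block exteriors. Indeed, the meridians of the arcs are non-separating, and the outer curve has punctures on one side and genus on the other. By (M2), each slab exterior is excellent.

The slab exteriors are glued along once-punctured copies of $\Omega$. All boundary curves of these copies are non-separating in the boundaries of the slab exteriors. By (M2), $P$ is excellent and each slab exterior is $\pi_1$-injective in $P$.

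Each slab is a deformation retract of $R$, and a loop in a slab can be moved off the arcs. So each slab exterior carries $H_1(R)$. Shrinking the slab exteriors into their own interiors makes them disjoint. ∎

## 3. Construction of the knot

Fix $G=(V,E)$ and $W$ as in Theorem B, and let $n=|V|$. The construction also uses an integer $N$, which we choose in Section 4.

### 3.1 The 2-complex

Thicken $G$ to a handlebody $Q$, with a meridian disc $D_e$ for each edge $e$. Embed $Q$ in $S^3$ as follows. The thickening of a spanning tree is a ball $B_0$. Run the remaining $m-n+1$ handles along push-offs of disjoint arcs in $\partial B_0$. Then
$$R_\infty=S^3\setminus\operatorname{int}Q$$
is a handlebody of genus $m-n+1\ge2$.

Let $\gamma_e=\partial D_e$ and $L=\bigcup_e\gamma_e$. These circles cut $\partial Q$ into planar surfaces $\Pi_v$, one for each $v\in V$, with
$$\chi(\Pi_v)=2-\deg v<0.$$

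Stabilise each disc $D_e$ by adding $W$ small unknotted handles. The result is a surface $\Sigma_e\subset Q$ of genus $W$ with boundary $\gamma_e$. A stabilisation adds a 1-handle to the region on each side. So the surfaces $\Sigma_e$ cut $Q$ into handlebodies $R_v$ of genus $W\deg v$, with
$$\partial R_v=\Pi_v\cup\bigcup_{e\ni v}\Sigma_e .$$

Call the surfaces $\Pi_v$ and $\Sigma_e$ *pages*, and let $Z$ be their union. Three pages meet along each $\gamma_e$. Call the handlebodies $R_v$ and $R_\infty$ *regions*.

### 3.2 The graph

Apply Lemma 2.2 in each $R_v$ with $r=\deg v-1$, and in $R_\infty$ with $r=1$. Slide the endpoints of the arcs along the boundaries of the regions to distinct points of $L$. If $e_1,\dots,e_d$ are the edges at $v$, arrange that the $j$-th arc in $R_v$ joins $\gamma_{e_j}$ to $\gamma_{e_{j+1}}$.

The union $\Gamma$ of $L$ and all these arcs is a connected trivalent graph. There are $2m-n+1$ arcs, so **$\Gamma$ has fewer than $4m$ vertices, whatever the values of $W$ and $N$**.

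Let $H$ be a thin regular neighbourhood of $\Gamma$. It consists of a ball for each vertex and a tube $D^2\times I$ for each edge. A tube along $L$ meets $Z$ in (three radii)$\times I$. The other tubes miss $Z$.

Write $Y_{v,1},\dots,Y_{v,N}\subset\operatorname{int}R_v\setminus H$ for the submanifolds given by Lemma 2.2.

### 3.3 The knot

Put three parallel strands in each tube along $L$, one through the midpoint of each of the three radii. Put two parallel strands in every other tube.

Eight strands now end on each vertex ball. The multigraph formed by the balls and strands is connected and has even degrees, so it has an Euler circuit. The circuit pairs the eight endpoints on each ball.

All vertex balls, with their three attaching discs, their eight endpoints and their intersection with $Z$, are copies of a single model. By (M1), fix a tangle with excellent exterior in this model for each pairing of the eight points. In each ball, insert the tangle with the pairing given by the Euler circuit. The result is a knot $K\subset H$.

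**Lemma 3.1.** *The knot $K$ is hyperbolic, and every $Y_{v,i}$ is $\pi_1$-injective in $S^3\setminus K$.*

*Proof.* We apply (M2) three times.

First cut $S^3\setminus\operatorname{int}H$ along the pages. The pieces are the exteriors of the arc systems in the regions, so they are excellent. The pages have negative Euler characteristic. Consequently each $\gamma_e$ is essential in the boundary of each adjacent region, and its parallel copies stay essential after the arcs are drilled out. So $S^3\setminus\operatorname{int}H$ is excellent.

Next cut the exterior of $K$ in $H$ along one punctured meridian disc in each tube. The pieces are the excellent tangle exteriors, and each disc has two or three punctures. The boundary curves are essential: the meridians of the strands are non-separating, and each outer curve has punctures on both sides. So the exterior of $K$ in $H$ is excellent.

Finally, glue these two manifolds along the closed surface $\partial H$, which has genus at least two. The exterior of $K$ in $S^3$ is excellent, so $K$ is hyperbolic.

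At each stage the pieces are $\pi_1$-injective in their union. With Lemma 2.2, this proves the second claim. ∎

### 3.4 Running time

A diagram of $K$ can be computed in time polynomial in $m$, $W$ and $N$. The blocks and tangles come from fixed lists. What needs comment is the identification of each region with the model handlebody of Lemma 2.2.

Take $B_0$ to be a convex prism, cut into convex cells by flat discs, and regard $S^3$ as its double. Take the 1-handles of $Q$ to be thin polyhedral tubes, and each stabilisation to be a small copy of one fixed model. The tubes need only polynomially many segments, because disjoint paths with prescribed endpoints on a sphere can be drawn efficiently with polynomially many bends [PW].

Each region is now explicitly a ball with solid tori attached along disjoint discs. For $R_v$, the ball is a convex cell with half-tubes attached, and there is one solid torus for each stabilisation. The half-tubes can be absorbed into disjoint collars of their attaching discs. For $R_\infty$, there is one solid torus around each 1-handle of $Q$. The model handlebody has the same form.

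To identify a region with its model, first match the solid tori by standard maps. Extend over the boundary spheres of the balls, respecting the prescribed endpoints, by cutting both spheres along disjoint paths. Then cone over the balls. These maps have polynomially many linear pieces, with rational data of polynomial length.

Hence $K$ is a polygon of polynomial size, and a generic projection gives the diagram.

## 4. The crosscap number of $K$

### The upper bound

For $X\subset V$, consider the mod 2 chain
$$Z_X=\sum_{e\in E}\Sigma_e+\sum_{v\in X}\partial R_v=\sum_{v\in X}\Pi_v+\sum_{e\text{ uncut}}\Sigma_e. \tag{2}$$
It contains either one or all three of the pages at each $\gamma_e$.

**Lemma 4.1.** *There is an absolute integer constant $c_0$ with the following property. For every $X\subset V$, the knot $K$ has a spanning surface $F_X$ that agrees with $Z_X$ outside $H$ and satisfies*
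$$b_1(F_X)\le 2W\,u(X)+c_0m .$$

*Proof.* Outside $H$ the pages are disjoint. We extend those of $Z_X$ into $H$.

In a tube along $L$, extend each page of $Z_X$ radially until it reaches its strand of $K$. If only one page is used, join the other two strands by a product strip disjoint from that page. In every other tube, join the two strands by a product strip.

The surface built so far meets the boundary of each vertex ball in four disjoint arcs, which pair the eight endpoints of the tangle. These arcs and the tangle together bound an embedded surface in the ball without closed components. To see this, move the four arcs to the equator, project to the equatorial disc, and take a checkerboard surface. Only finitely many configurations occur, so we can take these surfaces from a fixed finite list.

The resulting surface $F_X$ is embedded and has boundary $K$. Each of its components meets $K$, so it is connected.

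The part of $F_X$ in $H$ consists of $O(m)$ pieces from a fixed list, so its Euler characteristic is $O(m)$ in absolute value. It is glued along circles to the pages, whose total Euler characteristic is
$$\sum_{v\in X}(2-\deg v)+(1-2W)\,u(X)\ \ge\ -2m-2W\,u(X).$$
Since $b_1(F_X)=1-\chi(F_X)$, the bound follows. ∎

The constant $c_0$ does not depend on $N$. So we may now set
$$N=(2W+c_0)m+1 .$$
Lemma 4.1 then gives $b(K)<N$.

### The lower bound

**Lemma 4.2.** $b(K)\ge 2W\,u(G)-c_0m$.

*Proof.* By Lemmas 2.1 and 3.1, some spanning surface $F$ with $b_1(F)=b(K)$ meets fewer than $N$ of the $Y_{v,i}$. For each $v\in V$, choose one of them that misses $F$ and call it $Y_v$. Put
$$U=S^3\setminus\bigcup_{v\in V}Y_v .$$
This open set contains $F$, $Z$ and $H$, and hence every $F_X$.

*Step 1. For some $X\subset V$, the cycle $F+F_X$ is null-homologous in $U$.*

The cycle $F+F_\varnothing$ bounds a mod 2 three-chain $\Delta$ in $S^3$. Each $Y_v$ is connected and misses this cycle. So it lies either wholly inside $\Delta$ or wholly outside. Let $X$ be the set of $v$ for which it lies inside.

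The chain $\Delta+\sum_{v\in X}R_v$ misses every $Y_v$. Hence
$$F+F_\varnothing+\sum_{v\in X}\partial R_v$$
is null-homologous in $U$. By (2), the cycle
$$F_X+F_\varnothing+\sum_{v\in X}\partial R_v$$
is supported in the handlebody $H$, so it is null-homologous there. Adding these two cycles proves the claim.

*Step 2. The map $\bigoplus_{e\in E}H_1(\Sigma_e)\to H_1(U)$ is injective.*

Let $z=\sum z_e$ be a cycle with $[z_e]\neq0$ in $H_1(\Sigma_e)$ for some edge $e=vw$. Choose a closed curve $y$ in the interior of $\Sigma_e$ with $y\cdot z_e=1$.

The push-offs $y_v\subset\operatorname{int}R_v$ and $y_w\subset\operatorname{int}R_w$ cobound an annulus that meets $z$ an odd number of times. So one of them, say $y_v$, has odd linking number with $z$.

By Lemma 2.2, $y_v$ is homologous in $\operatorname{int}R_v$ to a cycle in $Y_v$. Since $z$ misses $\operatorname{int}R_v$, this cycle also has odd linking number with $z$. Therefore $z$ does not bound in $U$.

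*Step 3. Counting ranks.*

Take $X$ from Step 1. Glue abstract copies of $F$ and $F_X$ along their boundaries. This gives a closed surface $S$ and a map $f\colon S\to U$, with
$$f_*[S]=0,\qquad b_1(S)=b_1(F)+b_1(F_X).$$

For $\alpha,\beta\in H^1(U)$ we have
$$\langle f^*\alpha\smile f^*\beta,[S]\rangle=\langle\alpha\smile\beta,f_*[S]\rangle=0 .$$
The cup product pairing on $H^1(S)$ is non-degenerate, so the image of $f^*$ has dimension at most $b_1(S)/2$. The dual map $f_*\colon H_1(S)\to H_1(U)$ has the same rank.

On the other hand, $F_X$ contains $\Sigma_e$, minus a collar of its boundary, for every uncut edge $e$. By Step 2, $f_*$ has rank at least $2W\,u(X)$. Combining this with Lemma 4.1 gives
$$4W\,u(X)\le b_1(F)+b_1(F_X)\le b(K)+2W\,u(X)+c_0m .$$
Thus $b(K)\ge 2W\,u(X)-c_0m\ge2W\,u(G)-c_0m$. ∎

### Consequences

*Proof of Theorem B.* Lemmas 4.1 and 4.2, together with (1), give the estimate with $c=c_0+1$. Lemma 3.1 gives hyperbolicity. Since $N$ is polynomial in $m$ and $W$, Section 3.4 gives the running time. ∎

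*Proof of hardness in Theorem A.* Deciding whether a simple graph $G_0$ has $u(G_0)\le k$ is NP-hard, since this is the Max-Cut problem [GJS]. We may assume that $G_0$ has an edge.

Make $G_0$ connected by adding bridges, which does not change $u$. Then triple every edge. The resulting graph $G$ satisfies the hypotheses of Theorem B, and $u(G)=3u(G_0)$.

Take $W=cm+1$. Then $|C(K)-2W\,u(G)|<W$, so
$$u(G_0)\le k\iff C(K)\le(6k+1)W. \qquad ∎$$

*Proof of Corollary C.* Replace $q$ by $aq-B$ and adjust the constants, so that $q\le C\le Aq+B$. Given $G_0$, form $G$ as above and write $u=u(G)$. Bipartiteness can be tested in polynomial time, so we may assume $u\ge1$.

Apply Theorem B with $W=\lceil cm+B\rceil$, and evaluate $q$ on the resulting diagram. Then
$$q\le 2Wu+cm\le 3Wu,\qquad Aq\ge2Wu-cm-B\ge Wu .$$
Hence $u\le Aq/W\le 3Au$. This approximates Min-UnCut within the constant factor $3A$ in polynomial time, so P = NP by [OA]. ∎

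## 5. Membership in NP

Let $M$ be the exterior of $K$. We use generalised triangulations, in which the faces of tetrahedra are glued in pairs. Call a triangulation of $M$ *marked* if $\partial M$ consists of two triangles with one vertex, and a distinguished boundary edge $\mu$ is a meridian.

Define the *cost* of a spanning surface $S$ to be $1-\chi(S)$ if $S$ is non-orientable, and $2-\chi(S)$ if it is orientable. The cost is always at least $C(K)$.

We use the following published results.

1. If $K$ is non-trivial and a marked triangulation has one vertex and no normal sphere, then some fundamental normal spanning surface has cost $C(K)$ [JRST, Theorem 1].
2. A connected normal surface in such a triangulation is a spanning surface if and only if it meets $\mu$ once [BO, §3].
3. If every normal disc in a triangulation of $M$ is vertex-linking, then there is no normal sphere, and hence no interior vertex [JR, Proposition 5.15].
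4. Fundamental surfaces in a triangulation with $t$ tetrahedra have coordinates at most $2^{O(t)}$ [HLP].
5. Connectedness, orientability and Euler characteristic can be computed in polynomial time from normal coordinates written in binary [AHT].

It remains to reach a triangulation as in (1) through a short, checkable sequence of moves.

### The initial triangulation

From the diagram, construct in polynomial time a triangulation of $M$ with a simplicial meridian $\mu$ [HLP]. After subdividing, choose a simplicial loop $\lambda\subset\partial M$ that crosses $\mu$ at one vertex $p$ and otherwise misses it.

Attach a collar $\partial M\times I$. Triangulate its outer end by two triangles whose edges are $\mu$, $\lambda$ and a diagonal. Cut $\mu\times I$ and $\lambda\times I$ along $p\times I$, triangulate the two resulting discs, and cone off the remaining ball. This gives a marked triangulation of polynomial size.

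### Crushing

We use the crushing operation of Jaco and Rubinstein [JR], in the form given by Burton [Bu]. Combinatorially, it deletes the tetrahedra containing quadrilaterals of a given normal surface, and passes face gluings and boundary faces through the deleted tetrahedra. It takes polynomial time.

**Lemma 5.1.** *Let $K$ be non-trivial. In a marked triangulation of $M$, let $S$ be a normal sphere or disc that contains a quadrilateral. Crushing $S$, and keeping the component that carries the boundary, gives a marked triangulation of $M$ with fewer tetrahedra.*

*Proof.* The manifold $M$ is irreducible and has incompressible boundary, so $S$ cuts off a ball. If $S$ is a disc, then $\partial S$ is an inessential normal curve on the one-vertex torus, so it is the link of the vertex.

Cut along $S$, discard the ball, and collapse the remaining copy of $S$ to a point. This gives a cell decomposition of $M$ with the same two boundary triangles and the same meridian edge.

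By Burton's crushing lemma [Bu], the rest of the operation is a sequence of moves of two kinds. One flattens a triangular or bigonal pillow to a face. The other flattens a bigon face to an edge. We follow Burton's case analysis and keep track of the boundary.

Flattening a pillow preserves the marked manifold unless its two faces are glued to each other or both lie in the boundary. In those cases the pillow is an entire component, homeomorphic to a ball, $S^3$ or a lens space. So it is not $M$.

All bigons in $M$ are interior faces. There are three cases.

- The two edges are distinct and at most one lies in $\partial M$. Flattening then preserves the marked manifold.
- The two edges are distinct and both lie in $\partial M$. This is impossible, because distinct boundary edges have distinct slopes and $\partial M$ is incompressible.
- The two edges are identified. Since $M$ contains no projective plane, flattening splits off a connected summand along a sphere. This summand is $S^3$, and the other summand is $M$ with the same marked boundary.

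So the marking survives every move. At least one tetrahedron is deleted, because $S$ contains a quadrilateral. ∎

### The certificate

If $K$ is trivial, then $C(K)\le k$ holds for every $k\geq1$, and we use the unknot certificate of [HLP]. Suppose that $K$ is non-trivial.

If the current triangulation contains a normal disc that is not vertex-linking, write it as a sum of fundamental surfaces. No summand is vertex-linking, since such a summand would form a separate component. Some summand has positive Euler characteristic. It is therefore a fundamental sphere or disc containing a quadrilateral, and we crush it.

By Lemma 5.1 this process stops after polynomially many steps. By (3), the final triangulation satisfies the hypotheses of (1).

The certificate lists the fundamental surfaces that were crushed, followed by a fundamental spanning surface of cost at most $k$. By (1) it exists whenever $C(K)\le k$, and by (4) it has polynomial length. It can be checked in polynomial time using (2) and (5).

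Conversely, by Lemma 5.1, an accepted certificate for a non-trivial knot exhibits a spanning surface of cost at most $k$. So $C(K)\le k$. This completes the proof of Theorem A. ∎

## 6. Alternating knots

For a knot diagram $D$, put
$$d(D)=\max_{T,T'}|T\setminus T'|,$$
where $T$ and $T'$ range over the spanning trees of a checkerboard graph of $D$, regarded as sets of edges.

The connection between state circles and pairs of spanning trees is known: Ma, Wu and Jin [MWJ] use it to maximise the number of state circles in polynomial time. Combining it with [AK] and keeping track of orientability gives the following formula.

**Proposition 6.1.** *Let $D$ be an alternating diagram of a knot $K$ with at least one crossing. For a crossing $x$, let $D_x$ be the knot diagram obtained by smoothing $x$ against the orientation. Then*
$$C(K)=1+\min_x d(D_x).$$
*In particular, $C(K)$ can be computed from $D$ in polynomial time.*

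*Proof.* Consider any knot diagram, with checkerboard graph $(V,E)$ and graphic rank function $\rho$. Its Kauffman states correspond to subsets $A\subset E$. The state circles form the boundary of a planar neighbourhood of the subgraph $(V,A)$. There are $|V|+|A|-2\rho(A)$ of them, so the state surface has
$$b_1=2\rho(A)+|E\setminus A|-(|V|-1).$$

The matroid union theorem [Sc, Chapter 42] gives
$$\min_A\bigl(2\rho(A)+|E\setminus A|\bigr)=\max_{T,T'}|T\cup T'|,$$
and this number can be computed in polynomial time. Hence the least $b_1$ of a state surface equals $d$ of the diagram.

By Adams and Kindred [AK], $C(K)$ is the least cost of a state surface of the alternating diagram $D$. The only orientable state surface is that of the Seifert state, because an orientation of a state surface orients $K$ compatibly with every smoothing.

Changing one smoothing of the Seifert state gives a non-orientable surface and changes $b_1$ by one, so it does not increase the cost. Thus $C(K)$ is the least $b_1$ among the states other than the Seifert state.

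The states that differ from the Seifert state at $x$ are exactly the states of $D_x$, and their surfaces have one extra band. The least $b_1$ among them is $1+d(D_x)$. Minimising over $x$ proves the formula. ∎
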